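\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{\textbf{On the Polyharmonic Operator with a Finitely Smooth
Quasi-periodic Potential}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the operator $(-\Delta)^{l}+q(x)$ in $\R^{d}$, $d\geq2$, $l\geq1$,
where $q$ is quasi-periodic with any number of frequencies. The potential has
only finitely many derivatives, and the frequencies are fixed and satisfy an
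explicit Diophantine condition. We construct Bloch functions at every large
energy at which the density of states is not strongly concentrated. As a
consequence, the absolutely continuous spectrum fills a half-line up to a set
of small Hausdorff content, the gaps have finite total length, and transport
is ballistic on a corresponding subspace. The Bethe--Sommerfeld property
holds in full if the density of states is H\"older continuous with a
polynomially bounded constant. The case $l=1$ is the Schr\"odinger operator.
\end{abstract}

\section{Introduction}

The subject of this paper is the operator
\begin{equation}
L=(-\Delta)^{l}+q(x),\qquad q(x)=\sum_{n\in\Z^{\nu}}q_{n}e^{i(n\omega,x)},
\qquad x\in\R^{d},
\end{equation}
in $L_{2}(\R^{d})$. Here $\nu\geq d\geq2$ and $l\geq1$ are integers,
$\omega_{1},\dots,\omega_{\nu}\in\R^{d}$, $n\omega=\sum n_{j}\omega_{j}$, and
$|n|=\max|n_{j}|$. We assume that $q_{-n}=\overline{q_{n}}$, that $q_{0}=0$
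(a shift of the energy), and that for some finite $s$
\begin{equation}
Q:=1+\sum_{n}|q_{n}|(1+|n|)^{s}<\infty. \label{Q}
\end{equation}
The only condition on the frequencies is that, for some $\gamma,\tau>0$,
\begin{equation}
|\det(n^{1}\omega,\dots,n^{d}\omega)|\geq\gamma\,(\max_{i}|n^{i}|)^{-\tau}
\label{D}
\end{equation}
for all linearly independent $n^{1},\dots,n^{d}\in\Z^{\nu}$. This is a
version of the strong Diophantine condition of \cite{KPS}. The determinant is
a nontrivial integer combination of the $d\times d$ minors of $\omega$. Hence
(\ref{D}) holds for almost all $\omega$ by the Borel--Cantelli lemma. By
Liouville's inequality it also holds if the minors are algebraic and
rationally independent. For example, $\omega_{1},\dots,\omega_{d}$ may be the
standard basis and the coordinates of the other frequencies may be square
roots of distinct primes.

A Bloch function with quasimomentum $k\in\R^{d}$ and energy $\lambda$ is a
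function $\Psi(x)=\sum_{n}w(n)e^{i(k+n\omega,x)}$, where $w\in\ell^{1}$
satisfies $L_{k}w=\lambda w$. Here $L_{k}$ is the self-adjoint operator
\[
(L_{k}w)(n)=|k+n\omega|^{2l}w(n)+\sum_{m}q_{n-m}w(m)
\]
in $\ell^{2}(\Z^{\nu})$. We write $\lambda=\rho^{2l}$ and introduce the measure
\[
\N_{\rho}(I)=\int_{|k|\leq2\rho}\|1_{I}(L_{k})\delta_{0}\|^{2}\,dk .
\]
The same integral over all of $\R^{d}$ is $(2\pi)^{d}$ times the density of
states of $L$ (see \cite{Sh}). Fix $\theta\in(0,\frac12]$ and $M>d/\theta$.

\begin{definition}
The energy $\lambda=\rho^{2l}$ is called regular if
\begin{equation}
\N_{\rho}([\lambda-\eta,\lambda+\eta])\leq\eta^{\theta}
\quad\text{for all }0<\eta\leq\rho^{-M}. \label{reg}
\end{equation}
\end{definition}

\noindent\textbf{Main Theorem.} \emph{There is
$s_{0}=s_{0}(d,\nu,l,\tau,\theta,M)$ with the following property. If
(\ref{D}) holds and (\ref{Q}) holds with $s\geq s_{0}$, then for some
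$\lambda_{0}$ the set $\E$ of regular energies $\lambda\geq\lambda_{0}$
satisfies (a)--(c).}

\emph{(a) For $\rho^{2l}\geq\lambda_{0}$ the set $[\rho^{2l},\infty)\setminus\E$
is covered by intervals $I_{i}$ with
$\sum_{i}|I_{i}|^{2\theta}\leq C\rho^{d-M\theta}$.}

\emph{(b) Every $\lambda\in\E$ lies in the spectrum of $L$ and is not an
eigenvalue. For all directions $e\in\Sp$ outside a set of measure
$2\rho^{-\kappa}$, where $\kappa=\kappa(d,\nu,l,\tau)>0$, there is a Bloch
function of energy $\lambda$ with
$k=(\rho+O(\rho^{-3/2}))e$ and $\Psi(x)=e^{i(k,x)}+O(\rho^{-1/2})$.}

\emph{(c) There is a reducing subspace on which $L$ is unitarily equivalent
to multiplication by $\lambda$ in $L_{2}(\E;\ell^{2})$. Thus $L$ has
absolutely continuous spectrum of infinite multiplicity on $\E$. Every $f$ in
this subspace moves ballistically:
$\int_{|x|\leq|t|/2}|e^{-itL}f|^{2}dx\rightarrow0$ as $t\rightarrow\pm\infty$.}
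\medskip

Taking $\theta=\frac12$, we see that the gaps have finite total length. If
(\ref{Q}) holds for all $s$, then the part of $[\lambda,\infty)$ that carries
no absolutely continuous spectrum has measure $O(\lambda^{-\infty})$. Suppose
next that the density of states of every interval
$I\subset[\lambda/2,2\lambda]$ is at most $\lambda^{c}|I|^{2\theta}$ for large
$\lambda$, with a fixed $c$. Then all large energies are regular, provided
$M\theta>2lc$. So for $s\geq s_{0}$ the absolutely continuous spectrum
contains a half-line, which is the Bethe--Sommerfeld property.

We do not prove this property unconditionally: we do not know whether the
exceptional set in (a) can contain gaps. We also do not exclude singular
continuous spectrum.

The paper has four sections, and the proof has two main steps.

Step 1. In Section 2 we define the resonance set $X(N)$ of scale $N$ and
prove that its measure is at most a high negative power of $N$. The new tool
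is Lemma \ref{chain}: under (\ref{D}), no semi-algebraic set of small measure
contains a long chain of points $k+n\omega$. It lets us keep $\omega$ fixed,
and all bounds in it are polynomial, which is why finite smoothness is enough.

Step 2. In Section 3 we obtain asymptotic formulas for the quasimomenta whose
translates avoid the resonance sets. In Section 4 we show that most points of
the isoenergetic surface are of this kind. The danger is that a translate of
a piece of this surface may lie inside a resonance set. We prove that such
translations form polynomially many tiny clusters, and we avoid all of them
one scale in advance.

Let us turn to earlier work. For periodic potentials the Bethe--Sommerfeld
conjecture was proved for $d=2,3,4$ in \cite{DT,Sk,HM} respectively, among
other papers. For all dimensions see Veliev \cite{V}, Parnovski \cite{P} and
Parnovski and Sobolev \cite{PSo}. Our starting point is \cite{V}, where the
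potential is finitely smooth. The plan of cutting a simple set out of an
approximate isoenergetic surface comes from there and from \cite{P}.

For quasi-periodic potentials and $d=1$, absolutely continuous spectrum was
found by Dinaburg and Sinai \cite{DS} and Eliasson \cite{E}. For $d\geq2$ the
closest results are those of Karpeshina and Shterenberg \cite{KS}, for $d=2$
and four frequencies, and of Karpeshina, Parnovski and Shterenberg
\cite{KPS,KPS2}. In \cite{KPS} the absolutely continuous spectrum is shown to
contain a whole half-line, which is more than (a) gives. There, however, $q$
is a trigonometric polynomial, and $\omega$ belongs to a non-explicit set of
full measure that depends on the coefficients $q_{n}$. Exponentially decaying
coefficients are mentioned in \cite{KPS} as a possible extension. The proof
uses Cartan's lemma and Bourgain's removal of frequencies \cite{B2}, as do the
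related results \cite{JLS,Shi} for analytic potentials. We use neither. The
expansion of the density of states in \cite{PSh} shows that each single gap
is short, but does not control the total length of the gaps or the spectral
type. Some hypothesis beyond almost periodicity is necessary \cite{DFG}. To
our knowledge, absolutely continuous spectrum was not known for general
finitely smooth, or even $C^{\infty}$, quasi-periodic potentials with
$\nu>d\geq2$, for any frequencies.

Several ingredients are borrowed. Lemma \ref{sphere} adapts Bourgain's
separation argument \cite[Chapter 19]{B1}; compare the clusters in \cite{KPS}.
The idea that short chains and a variation of the energy suffice for a
multiscale analysis with polynomial bounds is due to Berti and Bolle
\cite{BB}. The use of semi-algebraic sets goes back to the work of Bourgain
and Goldstein (see \cite{B1}). Passing from eigenvectors of $L_{k}$ to the
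spectral type of $L$ is the usual duality argument, as in \cite{KPS,Shi}.

We finish with notation. All Lebesgue and surface measures are denoted by
$\mu$. We put $B_{N}(n)=\{m\in\Z^{\nu}:|m-n|\leq N\}$ and $B_{N}=B_{N}(0)$.
A norm without a subscript is the $\ell^{2}$ or $L_{2}$ norm. In an exponent,
$C$ and $c$ denote positive constants that depend only on $d,\nu,l,\tau$. As
factors they may also depend on $\omega,q,\theta,M$. We choose the parameters
in the following order:
\begin{equation}
\sigma\text{ small};\quad a\text{ a large integer};\quad b\text{ large};\quad
\kappa=\sigma/b,\ \ \beta=ab;\quad\alpha\text{ large};\quad s\text{ large}.
\label{par}
\end{equation}
Each depends on the preceding ones and on $d,\nu,l,\tau$. Only $\alpha$ and
$s$ depend on $\theta$ and $M$. Finally, $\rho$ is always sufficiently large.

A subset of $\R^{m}$ has \emph{complexity} at most $P\geq2$ if it is a Boolean
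combination of sign conditions on at most $P$ polynomials of degree at most
$P$. The complexity of a function is that of its graph. We use the following
facts, in which all dimensions are bounded in terms of $d$, and $R\geq1$.

(S1) A set defined from sets of complexity $P$ by a first order formula with
a bounded number of real variables has complexity at most $P^{C}$. A set of
complexity $P$ has at most $P^{C}$ components, and they are path connected. A
semi-algebraic function is $C^{1}$ near almost every point of its domain
\cite{BPR}.

(S2) A set of complexity $P$ is a union of at most $P^{C}$ sets of complexity
$P^{C}$ whose sections parallel to the last axis are connected. To see this,
fix the signs of all derivatives of the defining polynomials in the last
variable and apply Thom's lemma \cite{BPR}.

(S3) If $X\subset[-R,R]^{m}$ has complexity $P$ and $r\leq1$, then the
$r$-neighbourhood of $\partial X$ has measure at most $P^{C}R^{m}r$ \cite{W}.
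Applied to cones, this shows that a subset of $\Sp$ of complexity $P$
containing no cap of radius $r$ has measure at most $P^{C}r$.

(S4) Let $f$ be a $C^{1}$ function of complexity $P$ on an open subset of
$[-R,R]^{m}$. Then
$\mu\{|f|\leq\varepsilon,\ |\nabla f|\geq\eta\}\leq P^{C}R^{m}\varepsilon/\eta$.
Moreover $f(\{|\nabla f|\leq\eta\})$ is covered by $P^{C}$ intervals of length
$P^{C}R\eta$.

For the first claim in (S4), note that the set
$\{|f|\leq\varepsilon,\ |\partial_{i}f|\geq\eta/m\}$ meets a line parallel to
the $i$-th axis in at most $P^{C}$ intervals, each of length at most
$2m\varepsilon/\eta$. The second claim is a form of Yomdin's quantitative Sard
theorem \cite{YC}. For each value $t$ choose a point $u(t)$ with $f(u(t))=t$
and $|\nabla f(u(t))|\leq\eta$, taking midpoints of first components one
coordinate at a time. By (S1) the coordinates of $u(t)$ have at most $P^{C}$
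intervals of monotonicity, so $\int|u'|\,dt\leq P^{C}R$. It remains to use
$1=(\nabla f,u')\leq\eta|u'|$.

\section{Estimates for the Resonance Sets}

Put $h=(2l\rho^{2l-1})^{-1}$, $p(k)=h(|k|^{2l}-\lambda)$ and
$T=T(k)=h(L_{k}-\lambda)$. The first resonance set is the shell
\[
X_{0}=\{k:|p(k)|\leq2Qh\}\subset\{k:||k|^{2}-\rho^{2}|\leq2Q\}.
\]

An \emph{$H$-chain} is a finite sequence of distinct points
$n_{i}\in\Z^{\nu}$ with $|n_{i+1}-n_{i}|\leq H$. For a given $k$ we write
$\xi_{i}=k+n_{i}\omega$. A \emph{window} is a set of consecutive indices.

Let $V\subset\R^{\nu}$ be spanned by independent integer vectors
$n^{1},\dots,n^{r}$, $r\leq d$, of norm at most $P$, where $P$ is large.
Complete them to $d$ independent vectors by standard basis vectors. Then
(\ref{D}) shows that the least singular value of the matrix $(n^{i}\omega)$
is at least $P^{-C}$. Hence, with $\Pi_{V}$ the orthogonal projection onto
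$V\omega$,
\begin{equation}
|n|\leq P^{C}|n\omega|\quad(n\in V),\qquad
|\Pi_{V}\xi|\leq P^{C}\max_{i}|(\xi,n^{i}\omega)|\quad(\xi\in\R^{d}).
\label{D2}
\end{equation}
In the next three lemmas $\Lambda,C_{0},C_{1},C_{2}$ are large integers that
depend only on $d,\nu,\tau$, and $H,P$ are large integers.

\begin{lemma}\label{sphere}
If $H^{C_{0}}\leq\rho$, then an $H$-chain with all $\xi_{i}\in X_{0}$ has
fewer than $H^{C_{0}}$ points.
\end{lemma}

\begin{proof}
Let $W_{j}=H^{\Lambda^{d-j}}$ for $0\leq j\leq d$, and suppose that there is a
window $I_{0}$ of length $W_{0}$. For a window $I$ of length $W\geq H$, let
$V(I)$ be the span of the differences $n_{i'}-n_{i}$ with $i,i'\in I$. We have
\[
2|(\xi_{i},\xi_{i'}-\xi_{i})|\leq4Q+|\xi_{i'}-\xi_{i}|^{2}\leq W^{C}.
\]
If $\dim V(I_{0})\geq d$, then (\ref{D2}) gives $|\xi_{i}|\leq W_{0}^{C}$,
which is false for large $C_{0}$. So $\dim V(I_{0})\leq d-1$, and for
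$I\subset I_{0}$ we get $|\Pi_{V(I)}\xi_{i}|\leq W^{C}$ for all $i\in I$.

Given $I_{j}$, cut it into windows of length $W_{j+1}$. If one of them has a
smaller span than $I_{j}$, call it $I_{j+1}$ and continue. The process stops
at some $j<d$, and then all the pieces of $I_{j}$ have the span $V=V(I_{j})$.
Thus $|\Pi_{V}\xi_{i}|\leq W_{j+1}^{C}$ for all $i\in I_{j}$. Since
$\xi_{i}-\xi_{i'}\in V\omega$, (\ref{D2}) yields
$|n_{i}-n_{i'}|\leq W_{j+1}^{C}$ on $I_{j}$. The points are distinct, so
$W_{j}\leq W_{j+1}^{C}$. This is impossible for large $\Lambda$.
\end{proof}

\begin{lemma}\label{slab}
Consider a $P$-chain with $W_{0}=P^{\Lambda^{d}}$ points and a set $J$ of at
least $W_{0}/P$ indices such that $|\xi_{i}|\leq P$ for $i\in J$. Then the
points $\xi_{i}$, $i\in J$, do not lie between two parallel hyperplanes at
distance $P^{-C_{2}}$.
\end{lemma}

\begin{proof}
Suppose that they do. The determinant of any $d$ of their differences is then
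at most $CP^{d-1-C_{2}}$. By (\ref{D}), for large $C_{2}$ the differences
$n_{i}-n_{i'}$, $i,i'\in J$, span a space of dimension at most $d-1$. Choose
nested windows $I_{0}\supset\dots\supset I_{d}$ of lengths
$W_{j}=P^{\Lambda^{d-j}}$, in each of which $J$ has density at least $1/P$.
Let $V_{j}$ be the span of the differences over $J\cap I_{j}$. Then
$V_{j}=V_{j+1}$ for some $j$, so $V_{j}$ has an integer basis of norm at most
$PW_{j+1}$. As $|\xi_{i}-\xi_{i'}|\leq2P$, (\ref{D2}) gives
$|n_{i}-n_{i'}|\leq W_{j+1}^{C}$ on $J\cap I_{j}$. Hence
$W_{j}/P\leq W_{j+1}^{C}$, which is impossible for large $\Lambda$.
\end{proof}

\begin{lemma}\label{chain}
Let $X\subset[-H,H]^{d}$ have complexity at most $H$ and measure at most
$H^{-C_{1}}$. Then an $H$-chain with all $\xi_{i}\in X$ has fewer than
$H^{C_{1}}$ points.
\end{lemma}

\begin{proof}
Suppose that the chain has $t\geq H^{C_{1}}$ points, and put
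$\delta=H^{-C_{1}}$. The exponents $C$ below do not depend on $C_{1}$, which is
chosen last. Let $\pi_{m}$ be the projection onto the first $m$ coordinates.
For $m=d,\dots,1$ we construct a set $Y_{m}\subset[-H,H]^{m}$ of complexity
$H^{C}$ and measure at most $\delta_{m}=H^{C}\delta^{4^{m-d}}$ that contains
$\pi_{m}\xi_{i}$ for at least $tH^{-C}$ indices. We start from $Y_{d}=X$.

Let $Y_{m+1}$ be given, $m\geq1$. By (S2) we may assume that its vertical
sections are connected. Let $f(u)$ be the lower end of the section over $u$,
and let $O$ be the open set of points near which $f$ is defined and $C^{1}$.
Put $\varepsilon=\delta_{m+1}^{1/2}$ and $\pi_{m+1}\xi_{i}=(u_{i},v_{i})$.
Consider the points of the projection of $Y_{m+1}$ that are outside $O$ or
have a section longer than $\varepsilon$. They form a set of measure at most
$\varepsilon$. If this set contains $u_{i}$ for half of our indices, we take it
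as $Y_{m}$. Otherwise there is a set $J$ of at least $t/P_{1}$ indices,
$P_{1}=H^{C}$, such that
\[
u_{i}\in O,\qquad0\leq v_{i}-f(u_{i})\leq\varepsilon\qquad(i\in J).
\]

Let $P_{2}=H^{C}$ bound the number of intervals in (S4) for all the functions
$f(u)-(z,u)$, $z\in\R^{m}$. Put $P=\lceil4dHP_{1}P_{2}\rceil$ and
$W=P^{\Lambda^{d}}$. Cut the chain into windows of length $W$, discarding the
remainder. Call a window rich if it contains at least $W/(4P_{1})$ indices of
$J$. For large $C_{1}$ the rich windows contain at least $t/(2P_{1})$ indices
of $J$.

For $|n|\leq WH$ write $\pi_{m+1}(n\omega)=(y',y'')$, and consider the set of
$u\in O\cap(O-y')$ such that
\[
|f(u+y')-f(u)-y''|\leq\varepsilon,\qquad
|\nabla f(u+y')-\nabla f(u)|\geq\varepsilon^{1/2}.
\]
Let $Y_{m}$ be the union of these sets over $n$. It has complexity $H^{C}$
and, by (S4), measure at most $H^{C}\varepsilon^{1/2}$.

We claim that $u_{i}\in Y_{m}$ whenever $i\in J$ lies in a rich window.
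Suppose not, and put $z=\nabla f(u_{i})$. For every $j\in J$ in the same
window, the first inequality above holds with $u=u_{i}$ and $n=n_{j}-n_{i}$.
So the second fails, that is, $|\nabla f(u_{j})-z|<\varepsilon^{1/2}$. By (S4)
the numbers $v_{j}-(z,u_{j})$ lie in $P_{2}$ intervals of length
$H^{C}\varepsilon^{1/2}$. Therefore at least $W/P$ of the points $\xi_{j}$ lie
between two hyperplanes at distance $H^{C}\varepsilon^{1/2}$. For large
$C_{1}$ this contradicts Lemma \ref{slab}. So $Y_{m}$ has the required
properties.

Finally, $Y_{1}$ is a union of $H^{C}$ intervals of length at most
$\delta_{1}$. The same count in a rich window again contradicts Lemma
\ref{slab}.
\end{proof}

Now we define the resonance sets of higher scales. For an integer
$N\geq\rho^{\kappa}$, let $X(N)$ be the set of $k\in X_{0}$ for which some $u$
supported in $B_{2N}$ satisfies
\begin{equation}
|u(0)|^{2}>N^{2\alpha}\|1_{B_{N}}T(k)u\|^{2}+N^{-2\nu}\|u\|^{2}. \label{XN}
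\end{equation}
Write the right side as $\langle A(k)u,u\rangle$. Then (\ref{XN}) has a
solution exactly when $\langle A(k)^{-1}\delta_{0},\delta_{0}\rangle>1$. By
Cramer's rule, $X(N)$ has complexity at most $CN^{\nu}$. If $k\in X(N)$, we
can normalize $u$ so that
\begin{equation}
u(0)=1,\qquad\|u\|\leq N^{\nu},\qquad\|1_{B_{N}}Tu\|\leq N^{-\alpha}.
\label{wit}
\end{equation}

We say that a site $n$ is \emph{$(N,K)$-controlled} at $k$ if, for all bounded
$u$ and all $R\geq\max(2N,1)$,
\begin{equation}
|u(n)|\leq K\max_{B_{N}(n)}|Tu|+\tfrac12\max_{B_{R}(n)}|u|
+R^{-s/2}\|u\|_{\infty}. \label{con}
\end{equation}

\begin{lemma}\label{control}
(a) If $k+n\omega\notin X_{0}$, then $n$ is $(0,h^{-1})$-controlled.

(b) If $k+n\omega\notin X(N)$, then $n$ is $(N,N^{\alpha+\nu})$-controlled.

(c) Let $H$ be large and $u$ bounded. Suppose that each site of $B_{H}(n)$
either is a zero of $u$, or is $(N,K)$-controlled with $2N\leq H^{1/2}$ and
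with the first term on the right of (\ref{con}) at most $\varepsilon$. Then
$|u(n)|\leq2\varepsilon+3H^{-s/4}\|u\|_{\infty}$.
\end{lemma}

\begin{proof}
Translation by $n$ turns $T(k)$ into $T(k+n\omega)$, so we may take $n=0$.
Part (a) follows from $|p(k)||u(0)|\leq|Tu(0)|+h\sum|q_{-m}||u(m)|$ and
(\ref{Q}).

In (b) we may assume $k\in X_{0}$, because $h^{-1}\leq N^{\alpha}$. Then
(\ref{XN}) fails for $u'=1_{B_{2N}}u$. We have
$N^{-\nu}\|u'\|\leq\frac14\max_{B_{2N}}|u|$, and on $B_{N}$
\[
|Tu'|\leq|Tu|+QN^{-s}\max_{B_{R}}|u|+Q(R/2)^{-s}\|u\|_{\infty}.
\]
This gives (\ref{con}) when $s>2(\alpha+\nu)$.

For (c) take $R=H^{1/2}$ and $m_{i}=\max_{B_{iR}}|u|$. Then
$m_{i}\leq\varepsilon+\frac12m_{i+1}+H^{-s/4}\|u\|_{\infty}$ for $i\leq R$, and
we iterate this inequality.
\end{proof}

\begin{theorem}\label{ldt}
If $\lambda$ is regular, then $\mu(X(N))\leq N^{-\beta}$ for all
$N\geq\rho^{\kappa}$.
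\end{theorem}

\begin{proof}
We use induction on $N$. Put $A=2(\nu+1)(C_{1}+1)$, and choose a set $X^{*}$
and a step $H$ as follows.

If $N\leq\rho^{A}$, let $X^{*}=X_{0}$ and $H=\lfloor N^{1/(2AC_{0})}\rfloor$.
Then Lemma \ref{sphere} applies. If $N>\rho^{A}$, let
$N'=\lfloor N^{1/A}\rfloor$, $X^{*}=X(N')$ and $H=(N')^{\nu+1}$. Then Lemma
\ref{chain} applies, by the induction hypothesis and because
$\beta\geq(\nu+1)C_{1}$. In both cases $H\geq N^{c}$.

Fix $k\in X(N)$. Let $S$ consist of $0$ and of the ends of all $H$-chains
$0,n_{1},\dots,n_{t}$ with $k+n_{i}\omega\in X^{*}$ for $i\geq1$. By the lemma
that applies, $S\subset B_{N/4}$. If $0<\dist(n,S)\leq H$, then
$k+n\omega\notin X^{*}$. By Lemma \ref{control}, such a site is controlled with
a radius at most $\frac12(H/8)^{1/2}$ and with $K\leq N^{\alpha/4}$.

Take $u$ as in (\ref{wit}). Lemma \ref{control}(c), with $H/8$ in place of $H$,
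gives
\begin{equation}
|u(n)|\leq2N^{-3\alpha/4}+3(H/8)^{-s/4}N^{\nu}\quad\text{if }
\tfrac38H\leq\dist(n,S)\leq\tfrac58H. \label{mid}
\end{equation}
Let $U=\{n:\dist(n,S)\leq H/2\}\subset B_{N}$ and $v=1_{U}u$. The $\ell^{1}$
norm of $Tv-1_{U}Tu$ is at most the sum of $|q_{m-n}||u(n)|$ over the pairs
$(m,n)$ with exactly one member in $U$. If $|m-n|\leq H/8$, then (\ref{mid})
applies to $n$. The other pairs contribute at most
$2(2N+1)^{\nu}Q(H/8)^{-s}N^{\nu}$. By the choice of $\alpha$ and $s$, we obtain
$\|Tv\|\leq N^{-\alpha/2}$.

Let $\eta=2h^{-1}N^{-\alpha/2}$, and let $\Pi$ be the spectral projection of
$L_{k}$ for $[\lambda-\eta,\lambda+\eta]$. Then $\|(1-\Pi)v\|\leq\frac12$, and
so
\[
1=v(0)\leq\|v\|\,\|\Pi\delta_{0}\|+\tfrac12,\qquad
\|\Pi\delta_{0}\|\geq\tfrac12N^{-\nu}.
\]
For large $\alpha$ we have $\eta\leq N^{-\alpha/4}\leq\rho^{-M}$. Integrating
over $k\in X(N)$ and using (\ref{reg}), we get
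$\mu(X(N))\leq4N^{2\nu-\alpha\theta/4}\leq N^{-\beta}$.
\end{proof}

\section{Asymptotic Formulas for Eigenvalues and Bloch Functions}

We introduce the scales and the sets
\[
N_{0}=0,\quad N_{1}=\lceil\rho^{\kappa}\rceil,\quad N_{j+1}=N_{j}^{a},\quad
X_{j}=X(N_{1})\cap\dots\cap X(N_{j})\qquad(j\geq1),
\]
and put $r_{j}=N_{j+1}^{-b}$ for $j\geq0$. Thus $X_{j+1}\subset X_{j}$,
$r_{j+1}=r_{j}^{a}$ and $\frac12\rho^{-\sigma}\leq r_{0}\leq\rho^{-\sigma}$.
Let $\mathcal{A}=\{k:||k|-\rho|<1\}$.

\begin{definition}
Let $j\geq1$. A point $k\in\mathcal{A}$ is called $j$-simple if
$||k+n\omega|-\rho|\geq r_{0}/2$ for $0<|n|\leq N_{1}$, and
$k+n\omega\notin X_{i}$ whenever $0\leq i<j$ and $N_{i}<|n|\leq N_{i+1}$.
\end{definition}

Let $k$ be $j$-simple and $B^{*}=B_{N_{j}}\setminus\{0\}$. By Lemma
\ref{control}, every $n\in B^{*}$ is controlled with a radius that is at most
$N_{j-1}$ and \emph{less than} $|n|$. Hence the value $Tu(0)$ does not occur
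in the inequality (\ref{con}) for $n$. Define
$D:\ell^{2}(B^{*})\rightarrow\ell^{2}(\Z^{\nu}\setminus\{0\})$ by restricting
$Tv$ to $n\neq0$. Letting $R\rightarrow\infty$ in (\ref{con}), we get
\begin{equation}
\|v\|_{\infty}\leq K_{j}\|Dv\|_{\infty},\qquad
K_{j}=2N_{j-1}^{\alpha+\nu}\quad(j\geq2). \label{inj}
\end{equation}
For $j=1$ this holds with $K_{1}=8/r_{0}$, since $|p(k+n\omega)|\geq r_{0}/4$
on $B^{*}$ and $hQ\leq r_{0}/8$. Writing $\hat q=(q_{n})_{n\neq0}$, we can
therefore define
\[
v_{j}=-h(D^{*}D)^{-1}D^{*}\hat q,\qquad w_{j}=\delta_{0}+v_{j},\qquad
f_{j}(k)=\langle Tw_{j},w_{j}\rangle .
\]
Then $f_{j}$ is a real rational function of $k$ of degree at most $N_{j}^{C}$.
We also put $f_{0}=p$.

\begin{theorem}\label{asym}
Let $k$ be $j$-simple.

(a) $\|w_{j}\|_{1}\leq2$ and $\|Tw_{j}-f_{j}\delta_{0}\|\leq N_{j}^{-s/6}$.

(b) $\|v_{1}\|_{\infty}\leq\rho^{-3/4}$, and for $j\geq2$
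\[
\|w_{j}-w_{j-1}\|_{\infty}+|f_{j}-f_{j-1}|\leq N_{j-1}^{-s/7}.
\]

(c) The derivatives of $f_{1}-p$ of orders $0,1,2$ are at most $\rho^{-7/4}$.
The derivatives of $f_{j}$ of order at most $3$ are at most $N_{j}^{C\alpha}$.

(d) If $k\in X(N_{j})$, then $|f_{j}(k)|\leq3N_{j}^{-\alpha}$.
\end{theorem}

\begin{proof}
Write $N=N_{j}$. Let $z_{j}=h\hat q+Dv_{j}$, extended by $z_{j}(0)=0$, so that
$z_{j}=Tw_{j}$ away from the origin. By construction $D^{*}z_{j}=0$. This says
that $Tz_{j}=0$ on $B^{*}$. Lemma \ref{control}(c), with $H=N/4$ and
$\varepsilon=0$, gives $|z_{j}(n)|\leq3(N/4)^{-s/4}\|z_{j}\|$ for
$|n|\leq N/4$. Hence
\[
\|z_{j}\|^{2}=\langle z_{j},h\hat q\rangle
\leq\big(3Q(N/4)^{-s/4}+Q(N/4)^{-s}\big)\|z_{j}\|,
\]
and so $\|z_{j}\|\leq N^{-s/5}$.

Since $-Dv_{1}$ is an orthogonal projection of $h\hat q$, (\ref{inj}) gives
$\|v_{1}\|_{\infty}\leq8hQ/r_{0}\leq\rho^{-3/4}$. For $j\geq2$ we have
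$D(w_{j}-w_{j-1})=z_{j}-z_{j-1}$, whence
$\|w_{j}-w_{j-1}\|_{\infty}\leq4N_{j-1}^{\alpha+\nu-s/5}$. Summing over the
scales, we get $\|w_{j}\|_{1}\leq2$. The remaining claims in (a) and (b) follow
from
\[
f_{j}=Tw_{j}(0)+\langle z_{j},w_{j}\rangle,\qquad
Tw_{j}(0)=p(k)+h\sum_{m}q_{-m}w_{j}(m).
\]

(c) The matrix $D$ and its derivatives in $k$ have norm at most $N^{C}$, and
$\|(D^{*}D)^{-1}\|\leq N^{C}K_{j}^{2}$. This proves the bound for $f_{j}$. For
$j=1$ it shows that $v_{1}$ and its first two derivatives are
$O(hr_{0}^{-C})$, because $N_{1}\leq r_{0}^{-1}$. Now
\[
f_{1}-p=2h\operatorname{Re}\langle\hat q,v_{1}\rangle+\langle Tv_{1},v_{1}\rangle .
\]
So $f_{1}-p$ and its first two derivatives are $O(\rho^{-2+C\sigma})$, which is
enough for small $\sigma$.

(d) For $u$ as in (\ref{wit}) we have
$|\langle u,Tw_{j}\rangle|=|\langle Tu,w_{j}\rangle|\leq2N^{-\alpha}$. By (a),
$|f_{j}|\leq2N^{-\alpha}+N^{\nu-s/6}$.
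\end{proof}

\section{Simple Sets and the Absolutely Continuous Spectrum}

We call a real function $g$ on $\mathcal{A}$ \emph{admissible} if
$\|g-p\|_{C^{2}}\leq\rho^{-3/2}$. Its radial derivative is $1+O(\rho^{-1})$.
Hence its zero set is a surface $k(e)=(\rho+O(\rho^{-3/2}))e$, $e\in\Sp$.

\begin{lemma}\label{convex}
Let $g$ be admissible.

(a) If $0<|y|\leq\frac12$ and $t>0$, then
$\mu\{e:|g(k(e)+y)|\leq t\}\leq Ct/|y|$.

(b) Let $\Omega\subset\Sp$ be a cap of radius $r\leq1$, and let
$Z\subset\R^{d}$ be measurable. Suppose that a path in the set
$\{y:k(\Omega)+y\subset Z\}$ reaches a distance $\varepsilon\leq r/10$ from
its starting point. Then $\mu(Z)\geq cr^{2d}\varepsilon$.
\end{lemma}

\begin{proof}
(a) Within distance $\frac12$ of $k(e)$ we have
\[
\nabla g=e+O(\rho^{-1}),\qquad
\nabla^{2}g=\rho^{-1}(I+(2l-2)e\otimes e)+O(\rho^{-3/2}).
\]
The derivative of $k(e)$ along a unit tangent vector $v$ is
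$\rho v+O(\rho^{-1/2})$, by implicit differentiation. Therefore the function
$\varphi(e)=g(k(e)+y)-g(k(e))$ satisfies
\[
\varphi(e)=(e,y)+O(\rho^{-1}|y|),\qquad
\partial_{v}\varphi(e)=(v,y)+O(\rho^{-1/2}|y|).
\]
We may assume that $t\leq|y|/4$. Then our set lies in the belt
$|(e,y)|\leq|y|/2$. In this belt the derivative of $\varphi$ along the
meridians with pole $y/|y|$ is at least $|y|/2$ in modulus. This proves (a).

(b) Let the path start at $y_{0}$. Stop it at the first point $y_{1}$ at
distance $\varepsilon$, and put $y=y_{0}-y_{1}$. Consider the concentric cap of
radius $r/2$. By (a), at least half of its directions $e$ satisfy
$|g(k(e)+y)|>2\eta$, where $\eta=cr^{d-1}\varepsilon$.

Take such an $e$ with, say, $g(k(e)+y)>0$, and let $\xi=k(e)-te$ with
$0<t<\eta$. For the other sign take $\xi=k(e)+te$. Then $g(\xi)$ and
$g(\xi+y)$ have opposite signs. So $g(\xi+y_{0}-y')=0$ for some $y'$ on the
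path. This means that $\xi+y_{0}-y'=k(e')$, where $|e'-e|<r/2$. Hence
$\xi+y_{0}\in k(\Omega)+y'\subset Z$. The points $\xi$ fill a set of measure at
least $cr^{d-1}\eta$.
\end{proof}

\begin{theorem}\label{simple}
Let $\lambda$ be regular. There is a set $G\subset\Sp$ with
$\mu(\Sp\setminus G)\leq2\rho^{-\kappa}$ such that for every $e\in G$ some
point $k=(\rho+O(\rho^{-3/2}))e$ is $j$-simple for all $j$, and
$w=\lim w_{j}(k)$ satisfies
\begin{equation}
L_{k}w=\lambda w,\qquad w(0)=1,\qquad
|w(n)|\leq\rho^{-1/2}|n|^{-\nu-2l-1}\quad(n\neq0). \label{eig}
\end{equation}
\end{theorem}

\begin{proof}
We construct admissible functions $g_{j}$, with zero surfaces $k_{j}(e)$, and
decreasing sets $G_{j}\subset\Sp$ with the following properties.

Pr.1. The set $G_{j}$ and the restriction of $k_{j}$ to it have complexity at
most $N_{j+1}$.

Pr.2. If $j\geq1$, then all points within $r_{j-1}/5$ of $k_{j}(G_{j})$ are
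$j$-simple, and $g_{j}=f_{j}$ at these points.

Pr.3. For \emph{every} $y\in\R^{d}$ with $|y|\geq r_{j}/10$,
\begin{equation}
\mu\{e\in G_{j}:\dist(k_{j}(e)+y,X_{j})\leq\min(r_{j},|y|^{2})\}
\leq N_{j+1}^{-C_{3}}. \label{star}
\end{equation}
The exponent $C_{3}=C_{3}(d,\nu,l)$ is specified below and is fixed before $a$
and $b$.

We start with $g_{0}=p$ and $G_{0}=\Sp$. For these, Pr.3 is Estimation 1 below.
Suppose that $g_{j}$ and $G_{j}$ are constructed, and write $N=N_{j+1}$ and
$r=r_{j}=N^{-b}$. Let
\[
G'=\{e\in G_{j}:\dist(k_{j}(e)+n\omega,X_{j})>r
\text{ for }N_{j}<|n|\leq N\}.
\]
By (\ref{D2}), $|n\omega|\geq N^{-C}\geq r^{1/2}$ for these $n$. So by
(\ref{star}) each $n$ removes a set of measure at most $N^{-C_{3}}$. All points
within $r/2$ of $k_{j}(G')$ are $(j+1)$-simple.

Take a smooth function $\chi$ that equals $1$ within $r/4$ of $k_{j}(G')$,
vanishes beyond the distance $r/3$, and has $\|\chi\|_{C^{2}}\leq Cr^{-2}$. Put
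\[
g_{j+1}=g_{j}+\chi\,(f_{j+1}-f_{j}).
\]
We claim that
\begin{equation}
\|g_{j+1}-g_{j}\|_{C^{2}}\leq\min(2^{-j-1}\rho^{-3/2},\,r^{3}/2). \label{inc}
\end{equation}
For $j=0$ this follows from Theorem \ref{asym}(c). For $j\geq1$ apply Taylor's
formula on balls of radius $\varrho=N_{j}^{-s/21}<r/6$. By Theorem
\ref{asym}(b),(c), the $C^{2}$ norm of $f_{j+1}-f_{j}$ on the support of $\chi$
is at most $C(N_{j}^{-s/7}\varrho^{-2}+N^{C\alpha}\varrho)$. This gives
(\ref{inc}) for large $s$.

Thus $g_{j+1}$ is admissible and $|k_{j+1}-k_{j}|\leq r^{3}$. Also, Pr.2 holds
at level $j+1$ for any $G_{j+1}\subset G'$. For $e\in G'$ the point
$k_{j+1}(e)$ is the only zero of $f_{j+1}$ on the ray through $e$ within $r/4$
of $k_{j}(e)$. By (S1), the set $G'$ and the restriction of $k_{j+1}$ to it
have complexity at most $N^{C}$.

Let $Z$ be the closed $r_{j+1}$-neighbourhood of $X_{j+1}$. Define the set of
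dangerous translations
\[
Y=\{y\in\R^{d}:k_{j+1}(\Omega)+y\subset Z
\text{ for some cap }\Omega\subset G'\text{ of radius }r\}.
\]
By (S1) it has at most $N^{C}$ components. In Estimation 2 we show that each
of them has diameter at most $r^{3}$. In each component that meets
$\{|y|\geq r/10\}$ choose a point $y_{i}$ with $|y_{i}|\geq r/10$, and put
\begin{equation}
G_{j+1}=\{e\in G':\dist(k_{j}(e)+y_{i},X_{j})>r^{2}/100\text{ for all }i\}.
\label{G}
\end{equation}
By (\ref{star}), each $y_{i}$ removes a set of measure at most $N^{-C_{3}}$. We
choose $C_{3}$ so that the total number of the vectors $n$ and $y_{i}$ is at
most $N^{C_{3}-1}$. Then $\mu(G_{j}\setminus G_{j+1})\leq N^{-1}$. The
complexity of $G_{j+1}$, and of $k_{j+1}$ on it, is at most $N^{C}\leq N^{a}$,
which is Pr.1. Property Pr.3 at level $j+1$ is Estimation 3. This completes the
induction.

Put $G=\bigcap G_{j}$, and $k=\lim k_{j}(e)$ for $e\in G$. Since
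$|k-k_{j}(e)|\leq2r_{j}^{3}$, Pr.2 shows that $k$ is $j$-simple for all $j$ and
that $f_{j}(k)=g_{j}(k)\rightarrow0$. By Theorem \ref{asym}(b), $w_{j}$
converges in $\ell^{1}$ to a vector $w$, and for $n\neq0$
\[
|n|^{\nu+2l+1}|w(n)|\leq N_{1}^{\nu+2l+1}\rho^{-3/4}
+\sum_{j\geq1}N_{j+1}^{\nu+2l+1}N_{j}^{-s/7}\leq\rho^{-1/2}.
\]
Finally, $Tw=0$ by Theorem \ref{asym}(a).
\end{proof}

ESTIMATION 1. We prove (\ref{star}) for $j=0$. Let $t=\min(r_{0},|y|^{2})$, so
that $t\geq r_{0}^{2}/100$ and $t/|y|\leq r_{0}^{1/2}$. If
$\dist(\rho e+y,X_{0})\leq t$, then $||\rho e+y|-\rho|\leq2t$, and so
$|2\rho(e,y)+|y|^{2}|\leq5\rho t$. Thus $(e,y)/|y|$ lies in an interval of
length $5r_{0}^{1/2}$. Since $d\geq2$, these directions have measure at most
$Cr_{0}^{1/4}$. This is less than $N_{1}^{-C_{3}}$ for large $b$.
\medskip

ESTIMATION 2. We bound the diameters of the components of $Y$. We have
$N^{-\beta}=r_{j+1}=r^{a}$ and $\rho\leq r^{-1/\sigma}$. So Theorem \ref{ldt}
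and (S3) give
\[
\mu(Z)\leq N^{-\beta}+N^{C}\rho^{d}r_{j+1}\leq N^{C}r^{a-d/\sigma}.
\]
Choose at most $Cr^{-d}$ caps of radius $r/2$ such that every cap of radius $r$
contains one of them. Then $Y$ is covered by the sets
$\{y:k_{j+1}(\Omega)+y\subset Z\}$, where $\Omega$ runs over the chosen caps
that lie in $G'$. Each of these sets has at most $N^{C}$ components. They are
path connected, so by Lemma \ref{convex}(b) their diameters are at most
$N^{C}r^{a-2d-d/\sigma}$. The diameter of a connected set is at most the sum of
the diameters of finitely many sets that cover it. Hence each component of $Y$
has diameter at most $N^{C}r^{a-3d-d/\sigma}$. This is at most $r^{3}$ if
$a\geq3d+4+d/\sigma$ and $b$ is large.
\medskip

ESTIMATION 3. We prove (\ref{star}) at level $j+1$. Let
$t=\min(r_{j+1},|y|^{2})$, and let $\Sigma$ be the set of $e\in G_{j+1}$ with
$\dist(k_{j+1}(e)+y,X_{j+1})\leq t$. There are three cases.

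Case 1: $r_{j+1}/10\leq|y|\leq r/10$. For $e\in\Sigma$ there is a point
$k'\in X_{j+1}$ within $2t$ of $k_{j+1}(e)+y$. It lies within $r/5$ of
$k_{j+1}(e)$. By Pr.2 and Theorem \ref{asym}(d),
$|g_{j+1}(k')|\leq3N^{-\alpha}\leq t$, provided $\alpha\geq2ab+1$. Hence
$|g_{j+1}(k_{j+1}(e)+y)|\leq5t$. Lemma \ref{convex}(a) gives
$\mu(\Sigma)\leq Ct/|y|\leq Cr_{j+1}^{1/2}$.

Case 2: $|y|\geq r/10$ and $y\notin Y$. Then $\Sigma$ has complexity $N^{C}$
and contains no cap of radius $r$. By (S3), $\mu(\Sigma)\leq N^{C}r$.

Case 3: $|y|\geq r/10$ and $y\in Y$. Then $|y-y_{i}|\leq r^{3}$ for some $i$.
Since $X_{j+1}\subset X_{j}$, any $e\in\Sigma$ would satisfy
\[
\dist(k_{j}(e)+y_{i},X_{j})\leq r_{j+1}+2r^{3}<r^{2}/100 .
\]
This contradicts (\ref{G}), so $\Sigma$ is empty.

In all three cases $\mu(\Sigma)\leq N^{-aC_{3}}=N_{j+2}^{-C_{3}}$, once $b$ is
large in terms of $a$. The proof of Theorem \ref{simple} is now complete.

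\begin{remark}
Put $F_{j}=(f_{j}-p)/h$. For the points $k$ of Theorem \ref{simple} and all
$j\geq1$, Theorem \ref{asym}(b) gives the asymptotic formulas
\[
\lambda=|k|^{2l}+F_{j}+O(N_{j}^{-s/8}),\qquad
\Psi(x)=\sum_{|n|\leq N_{j}}w_{j}(n)e^{i(k+n\omega,x)}+O(N_{j}^{-s/8}).
\]
Here $F_{j}$ and $w_{j}$ are explicit rational functions of $k$ and $\lambda$,
and $N_{j}\geq\rho^{\kappa a^{j-1}}$. So the formulas are of arbitrary order.
\end{remark}

\begin{proof}[Proof of the Main Theorem]
(a) Let $R$ be a power of $2$. Each non-regular $\lambda$ with
$R\leq\rho\leq2R$ is the centre of an interval $I$ of half-length
$\eta\leq R^{-M}$ with $\N_{2R}(I)>\eta^{\theta}$. The total mass of $\N_{2R}$
is at most $CR^{d}$. By Vitali's lemma, there is a disjoint family of these
intervals whose fivefold dilates cover all such $\lambda$. For this family
$\sum\eta_{i}^{2\theta}\leq R^{-M\theta}\sum\eta_{i}^{\theta}\leq CR^{d-M\theta}$.
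It remains to sum over $R$. Note also that $\E$ is a Borel set, since
(\ref{reg}) need only be checked for rational $\eta$ and for $\eta=\rho^{-M}$.

(b) Theorem \ref{simple} gives the Bloch functions. By (\ref{eig}),
$|\Psi|\geq\frac12$, and the derivatives of $\Psi$ up to order $2l$ are
bounded. Smooth cutoffs of $\Psi$ to large balls form a Weyl sequence, so
$\lambda$ lies in the spectrum.

Suppose that $L\psi=\lambda\psi$ with $\psi\in L_{2}$. For almost every $k$ the
sequence $u(n)=\hat\psi(k+n\omega)$ solves $T(k)u=0$. For
$k\in X_{0}\setminus X(N)$ the inequality (\ref{XN}) fails for $1_{B_{2N}}u$.
Integrating over these $k$, we get
\[
\int_{X_{0}\setminus X(N)}|\hat\psi|^{2}
\leq C(N^{2\alpha+\nu-2s}+N^{-\nu})\|\psi\|^{2}.
\]
Let $N\rightarrow\infty$. By Theorem \ref{ldt}, $\hat\psi=0$ on $X_{0}$. Then
$2Q\|\psi\|\leq\|((-\Delta)^{l}-\lambda)\psi\|\leq Q\|\psi\|$, so $\psi=0$.

(c) Fix a small $\varepsilon_{0}>0$. Let $\K$ be the set of $k$ with $|k|\geq1$
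for which $L_{k}$ has an eigenvector $w_{k}$ with $w_{k}(0)=1$ and
$|w_{k}(n)|\leq\varepsilon_{0}|n|^{-\nu-2l-1}$ for $n\neq0$. No two such
vectors are orthogonal, so the eigenvalue $E(k)$ is unique. These vectors range
over a compact subset of $\ell^{1}$. Hence $\K$ is closed, and $w_{k}$ can be
chosen as a Borel function of $k$. For $k,k'\in\K$,
\[
(E(k)-E(k'))\langle w_{k},w_{k'}\rangle
=\sum_{n}\big(|k+n\omega|^{2l}-|k'+n\omega|^{2l}\big)
w_{k}(n)\overline{w_{k'}(n)} .
\]
So $E$ is locally Lipschitz on $\K$. If $k\neq k'$ lie on one ray, then the
$n$-th bracket is at most $(C|n|)^{2l-1}$ times the bracket for $n=0$ in
modulus. For small $\varepsilon_{0}$ this gives
\begin{equation}
\frac12\leq\frac{E(k)-E(k')}{|k|^{2l}-|k'|^{2l}}\leq2. \label{ray}
\end{equation}
Therefore the map $k\mapsto(E(k),k/|k|)$ is injective on $\K$. It takes
Lebesgue measure to a measure equivalent to $d\lambda\,de$ on its image. By
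Theorem \ref{simple}, the section of this image over each $\lambda\in\E$ has
positive measure, if $\lambda_{0}$ is large. Hence multiplication by $E$ in
$L_{2}(\K')$, where $\K'=E^{-1}(\E)$, is unitarily equivalent to multiplication
by $\lambda$ in $L_{2}(\E;\ell^{2})$.

Let $\mathcal{F}$ be the unitary Fourier transform. For $\phi\in L_{2}(\K')$
put
\[
\W\phi=\sum_{n}e^{i(n\omega,x)}\mathcal{F}^{-1}\big[w_{k}(n)\phi(k)\big].
\]
The term $n=0$ is an isometry, and the norms of the other terms add up to at
most $\frac12$. So $\W$ is bounded and bounded below. For $\phi$ with bounded
support, the equation $L_{k}w_{k}=E(k)w_{k}$ gives $L\W\phi=\W E\phi$. Hence
$e^{-itL}\W=\W e^{-itE}$. The range of $\W$ therefore reduces $L$, and the
isometric factor in the polar decomposition of $\W$ is the required unitary
equivalence.

It remains to prove the ballistic bound. By density and by the norm convergence
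of the series for $\W$, it suffices to treat one term
$\mathcal{F}^{-1}[e^{-itE}\phi]$, where $\phi$ has bounded support. Extend $E$
from this support to a Lipschitz function on $\R^{d}$. The characteristic
function of $x/t$ in this state is
\[
\int e^{it(E(k+y/t)-E(k))}\phi(k)\overline{\phi(k+y/t)}\,dk .
\]
By Rademacher's theorem it tends to $\int e^{i(y,\nabla E(k))}|\phi(k)|^{2}dk$.
So $x/t$ converges in distribution to $\nabla E$. By (\ref{ray}),
$|\nabla E|\geq1$ almost everywhere on the support of $\phi$. Thus the mass in
$\{|x|\leq|t|/2\}$ tends to zero.
\end{proof}

\end{document}
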